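\documentclass{elsart}
\usepackage{amssymb,amsfonts}
\newcommand{\trace}{\mathop{\rm Tr}\nolimits}
\newcommand{\Var}{\mathop{\rm Var}\nolimits}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\id}{\mathbb{I}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\begin{document}
\begin{frontmatter}
\title{The Area Law Fails on Graphs of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The area law bounds the entanglement entropy of a gapped ground state by a constant times the
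number of interactions crossing the cut. The known counterexamples on general graphs use particles
of unbounded dimension, or unboundedly many interactions per particle. We show that neither is needed.
We construct frustration-free nearest-neighbour Hamiltonians on graphs of maximum degree three, with local
dimension at most $27$, terms of norm at most one, a unique ground state, and a gap bounded below independently
of the number $N$ of sites, in which a cut of at most $N^{1-\epsilon}$ edges carries entropy at least $cN$.
The law also fails on graphs of subexponential growth, in which every ball of radius $r$ has at most
$\exp(C\sqrt r\log r)$ sites.
\end{abstract}
\end{frontmatter}

\section{Introduction\label{sec:intro}}
The entanglement entropy of a set $A$ of sites in a pure state is $S(A)=-\trace\rho_A\log\rho_A$,
where $\rho_A$ is the reduced state. For a typical state it is proportional to the volume.
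Ground states of gapped Hamiltonians are expected to be far less entangled.
Let the sites be the vertices of a graph, let $H=\sum_e h_e$ have one bounded term for each edge,
and write $\partial A$ for the set of edges between $A$ and its complement.
\begin{definition}
A family of Hamiltonians with unique ground states obeys the area law if there is a constant $C$ such that
$S(A)\le C|\partial A|$ for every member of the family and every set $A$.
\end{definition}
A uniform spectral gap implies the area law for chains \cite{hastings}. On the square lattice an area law was proved for
locally gapped frustration-free systems in \cite{aag}, and a proof from the global gap alone has recently been
presented in \cite{openai}.

In higher dimensions a principal tool is a bound on entangling rates.
Audenaert's triangle inequalities for the telescopic relative entropy \cite{tre2} led to a proof \cite{skew} of
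Bravyi's small incremental mixing conjecture \cite{bravyi}; the first proof is in \cite{vmv} and the sharp constant
in \cite{stott}. It follows that an interaction $h$ between $D$-dimensional subsystems changes the entanglement at a rate
$O(\|h\|\log D)$, and hence that the area law on a lattice is inherited along gapped paths of Hamiltonians \cite{vmv,mavv}.
This leaves open whether the gap enforces the law in the first place.

The rate bound holds on every graph, and so does an area law for the entanglement spread of gapped ground states \cite{ahs}.
One may therefore ask whether the area law needs any geometry at all. The closest earlier result is due to
Aharonov, Harrow, Landau, Nagaj, Szegedy and Vazirani \cite{ahlnsv}:
\begin{theorem}\label{th:old}
There is a uniformly gapped family of local Hamiltonians on $N$ particles of bounded dimension, with a cut crossed by
a single edge, for which the ground state entropy across that cut grows as a positive power of $N$.
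\end{theorem}
In that family the number of interactions per particle is unbounded, and so is the total interaction strength at a site.
It thus lies outside the usual setting of quantum spin systems, in which information propagates at a bounded speed.
Other known violations either let the gap close \cite{gh,abhht} or concern only R\'enyi entropies of order
below one \cite{kuwahara}. To our knowledge the case in which degree, local dimension, interaction strength and inverse gap
are all bounded has remained open.

Here we settle that case in the negative (Section \ref{sec:main}). The entropy can be extensive across a
cut that is polynomially smaller than the system. Moreover, the area law already fails on graphs of uniformly
subexponential growth, which are not expanders. We do not decide the conjecture for the lattices
$\mathbb{Z}^D$, $D\ge3$. Our examples show that a proof of it must use more than bounded interactions and
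subexponential growth.

The mechanism is as follows. The two sides share many encoded Bell pairs, and the Hamiltonian tests them.
There are more tests than edges in the cut, so most tests take turns in using an edge, and each of these is carried out
only with a tiny probability. A code ensures that every error either fails a test carried out with constant probability,
or fails so many of the rare tests that their total probability is again a constant.

Section \ref{sec:pre} fixes notation and describes the circuits that carry out the tests. We call them
\textit{lazy networks}, because in the ground state most of their gates are idle.

\section{Preliminaries\label{sec:pre}}
\subsection{Notations}
Logarithms are to base $2$. The min-entropy $S_\infty(A)=-\log\|\rho_A\|$ is a lower bound on $S(A)$ and on every
R\'enyi entropy. The complement of $A$ is $\bar A$. The largest number of vertices in a ball of radius $r$ of a given graph
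is $v(r)$; note that $v(r+r')\le v(r)v(r')$. Constants implied by $O(\cdot)$ are absolute.

For a binary vector $a$ indexed by qubits, $X(a)$ and $Z(a)$ are the products of the Pauli operators $X$, respectively $Z$,
over the support of $a$. Thus $X(a)$ and $Z(a')$ commute iff $\langle a,a'\rangle=0$ in $\F$.
Standard basis vectors over $\F$ are written $\delta_i$.

\begin{definition}
A $\Delta$-gapped trivalent system is a Hamiltonian $H=\sum_e h_e$ on a finite graph of maximum degree three, with sites of
dimension at most $27$, such that each $h_e$ is a projector acting on the two ends of the edge $e$,
the kernel of $H$ is one-dimensional, and all non-zero eigenvalues of $H$ are at least $\Delta$.
\end{definition}

\subsection{Lazy networks}
A lazy network is a finite directed acyclic graph, whose vertices and edges we call \textit{nodes} and \textit{wires}.
Each wire has two \textit{ports}: an output of the node where it starts and an input of the node where it ends.
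A \textit{pattern} is a set $\eta$ of ports, said to be \textit{active}. It is \textit{legal} if the end of
each wire is active only if its start is, and if every node obeys the rules for its type:
\begin{center}
\small
\begin{tabular}{lccll}
type & inputs & outputs & an active output requires & exclusion\\ \hline
data & 0 & 2 & nothing & at most one active output\\
source & 0 & 1 & nothing & \\
relay & 1 & 1 & the input active & \\
fork & 1 & 2 & the input active & \\
switch & 1 & 2 & the input active & at most one active output\\
sum & 2 & 1 & both inputs active & \\
merge & 2 & 1 & some input active & at most one active input\\
test & 1 & 0 & &
\end{tabular}
\end{center}
The set of legal patterns is denoted by $\cL$. We write $\eta+p$ for $\eta\cup\{p\}$ when $p\notin\eta$.
The \textit{successors} of an input are the outputs of its node, and the successor of an output is the other end of its wire.
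The rules have the following consequence:
\be\label{eq:remove}
\mbox{if }\eta+p\in\cL,\mbox{ then }\eta\in\cL\mbox{ iff no successor of $p$ lies in $\eta$.}
\ee
For an input of a merge node this holds because the other input is inactive.

Each data node holds a qubit, and its outputs are labelled $X$ and $Z$. Every active port carries a \textit{value} in $\F$.
At an output of a data node the value is a \textit{reading} $x$, which stands for the eigenvalue $(-1)^x$ of the
corresponding Pauli operator. At an output of any other node it is the sum of the values of the active inputs
(zero for a source). At the end of a wire it is the value at the start. A legal pattern and its readings thus determine all values.

We identify a test node with its single port.
\begin{definition}
For each test node $t$ let $P_t$ be an operator $X(a)$ or $Z(a)$ on the data qubits. The network realises the $P_t$ if,
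in every legal pattern containing $t$, the outputs corresponding to the factors of $P_t$ are active and the value at $t$
is the sum of their readings. A certificate for $t$ is a legal pattern containing $t$.
\end{definition}
When the $P_t$ commute, a joint eigenspace is said to \textit{violate} $t$ if $P_t=-1$ on it.

\subsection{The Hamiltonian of a network}
The following is a variant of the Feynman--Kitaev construction \cite{ksv}, with many local clocks as in \cite{bt}
and a bias towards early times as in \cite{cln}. Throughout, $\lambda=1/36$.

Give each port a three-dimensional space with basis $\ket{\bot}$ (inactive), $\ket0$, $\ket1$.
The sites are the nodes, each comprising its ports and its data qubit, if any; their dimension is at most $27$.
The Hamiltonian $H_0$ is the sum of three kinds of projectors.

\textit{Constraints.} For each wire and each node other than a data node, take the projector onto the basis states that break
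its rules for activity or for values. For a data node, take the projector onto the orthogonal complement of the span of
$$
\ket{\bot,\bot}\otimes\mathbb{C}^2,\qquad \ket{x,\bot}\otimes\ket{X=(-1)^x},\qquad \ket{\bot,x}\otimes\ket{Z=(-1)^x}\qquad(x=0,1).
$$

\textit{Moves.} For a port $p$, let $\Lambda_p$ project onto those basis states of the other ports of its node and its wire
for which the activity rules of that node and wire hold both with $p$ active and with $p$ inactive.
Let $D_p^0$ and $D_p^1=\id-D_p^0$ project onto the states in which the value prescribed for $p$ is $0$, respectively $1$.
For an output of a data node these are the eigenprojectors of $X$ or $Z$. Otherwise they are diagonal projectors on the
ports of which $p$ is a successor, an inactive port counting as $0$. Put
$$
R_p=\Lambda_p\sum_{x=0}^1\ket{x}\bra{\bot}_p\,D_p^x,\qquad
h_p=\frac{R_pR_p^*+\lambda R_p^*R_p-\sqrt\lambda\,(R_p+R_p^*)}{1+\lambda}.
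$$
Since $R_p$ is a partial isometry with $R_p^2=0$, the move term $h_p$ is a projector.
It acts only on the two nodes joined by the wire of $p$.

\textit{Tests.} For each test node $t$, take $\ket1\bra1_t$.

For $\eta\in\cL$ and an assignment $\zeta$ of readings to the active outputs of data nodes, let $\ket{\eta,\zeta}$ be the
resulting basis state of the ports. Let $D_{\eta,\zeta}$ be the product of the corresponding eigenprojectors, which act
on distinct data qubits. Define an isometry by
$$
V(\ket\eta\otimes\psi)=\sum_\zeta\ket{\eta,\zeta}\otimes D_{\eta,\zeta}\psi ,
$$
where $\ket\eta\in\ell^2(\cL)$ and $\psi$ is a state of the data qubits.
On $\ell^2(\cL)$, let $E_t$ be the indicator of $t\in\eta$, and let $l_p$ be the projector onto the span of the orthonormal vectors
\be\label{eq:vec}
\frac{\ket{\eta+p}-\sqrt\lambda\,\ket\eta}{\sqrt{1+\lambda}},\qquad \eta,\ \eta+p\in\cL .
\ee
Put $L=\sum_p l_p$.
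\begin{lemma}\label{lem:form}
Suppose the network realises the $P_t$. The range $\cK$ of $V$ is invariant under $H_0$, we have $H_0\ge\id$ on $\cK^\perp$, and
\be\label{eq:form}
V^*H_0V=L\otimes\id+\sum_t E_t\otimes\frac{\id-P_t}{2}.
\ee
\end{lemma}
\textbf{Proof.}
The constraints commute, as they are block diagonal in the port basis and no two act on the same data qubit.
Their common kernel is spanned by the vectors $\ket{\eta,\zeta}\otimes D_{\eta,\zeta}\psi$, so it equals $\cK$,
and their sum is at least $\id$ on $\cK^\perp$.

Let $r_p=\sum\ket{\eta+p}\bra\eta$, summed over the pairs in (\ref{eq:vec}).
By (\ref{eq:remove}), in such a pair no other value depends on that of $p$.
Hence $R_pV=V(r_p\otimes\id)$, and $D_p^0+D_p^1=\id$ gives $R_p^*V=V(r_p^*\otimes\id)$.
Therefore $h_pV=V(l_p\otimes\id)$.
If $t\in\eta$ and $t$ has value $x$ in $\ket{\eta,\zeta}$, then $D_{\eta,\zeta}P_t=(-1)^xD_{\eta,\zeta}$.
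So $\ket1\bra1_tV=V(E_t\otimes(\id-P_t)/2)$. All terms thus preserve $\cK$, and all are positive.
\qed

\section{Main results\label{sec:main}}
Our first theorem gives a volume law across a small cut.
\begin{theorem}\label{th:volume}
There are constants $\Delta,c,\epsilon>0$ and $\Delta$-gapped trivalent systems with arbitrarily large numbers $N$ of sites,
each containing a set $A$ such that
$$
|\partial A|\le N^{1-\epsilon}\qquad\mbox{and}\qquad S(A)\ge S_\infty(A)\ge cN .
$$
\end{theorem}
In particular $S(A)\ge c|\partial A|^{1+\epsilon}$, so logarithmic corrections cannot repair the area law.
The violation holds for R\'enyi entropies of every order. The constants $\Delta,c,\epsilon$ given by the proof are small, and we
have not tried to optimise them.

The second theorem trades the size of the violation for a much more restricted geometry.
\begin{theorem}\label{th:growth}
There is a constant $\Delta>0$ with the following property. For every integer $\nu\ge1$ there are a constant $C_\nu$ and
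$\Delta$-gapped trivalent systems with arbitrarily large numbers $N$ of sites, whose graphs satisfy
$$
v(r)\le\exp(C_\nu\sqrt r\log r)\qquad\mbox{for all }r\ge2,
$$
each containing a set $A$ with $S_\infty(A)\ge(\log N)^\nu\,|\partial A|>0$.
\end{theorem}
On these graphs the stability argument of \cite{vmv,mavv} applies. It shows that no gapped deformation of bounded length
removes the violation:
\begin{corollary}\label{cor:phase}
Fix $\nu$ and $\beta,\gamma>0$. Let $H(\theta)=\sum_eh_e(\theta)$, $0\le\theta\le1$, be a continuously differentiable path of
nearest-neighbour Hamiltonians that starts at a system of Theorem \ref{th:growth}. Assume that
$\|h_e(\theta)\|,\|h_e'(\theta)\|\le\beta$ and that $H(\theta)$ has a unique ground state with gap at least $\gamma$.
Then the ground state of $H(1)$ has $S(A)\ge((\log N)^\nu-C)|\partial A|$, where $C$ depends only on $\nu,\beta,\gamma$.
\end{corollary}

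Both theorems come from two propositions. The first says that rarely executed tests add up.
\begin{proposition}\label{prop:gap}
Let a lazy network realise commuting operators $P_t$, and let each test $t$ have a certificate with at most $\ell_t$ ports.
Suppose that the common $+1$ eigenspace of the $P_t$ is spanned by a unit vector $\Phi$, and that every other
joint eigenspace satisfies
\be\label{eq:weight}
\sum_{t\ {\rm violated}}41^{-\ell_t}\ge\mu,
\ee
where $0<\mu\le1$. Then the underlying graph carries a $(\mu/84)$-gapped trivalent system.
If no wire enters $A$ from $\bar A$, and the Schmidt coefficients of $\Phi$ across this cut are at most $2^{-k/2}$,
then the ground state has $S_\infty(A)\ge k-2|\partial A|$.
\end{proposition}
Many weak terms also replace a strong one in the gadgets of Cao and Nagaj \cite{cn}, which underlie Theorem \ref{th:old}.
There the weak terms act on the same particles, which makes the degree large.
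In our second proposition a code supplies the redundancy instead.
\begin{proposition}\label{prop:net}
There is an absolute integer constant $\kappa$ such that the following holds for all integers $d,s,M\ge1$.
Put $K=2^d$ and $J=2^{10}K^3M^6$. There are a lazy network with $N$ nodes and a set $A$ that no wire enters, such that:
\begin{enumerate}
\item[(a)] the network realises commuting operators whose common $+1$ eigenspace is spanned by a unit vector with
Schmidt coefficients at most $2^{-J^2/2}$;
\item[(b)] each test is either short, with a certificate of at most $\kappa$ ports, or long, with a certificate of at most
$\kappa ds$ ports, and every other joint eigenspace violates a short test or more than $M$ long tests;
\item[(c)] $J^2\le N\le\kappa s^2J^2$ and $0<|\partial A|\le96sJ^2/K$;
\item[(d)] $v(r)\le\kappa r^5$ for $1\le r\le s/16$.
\end{enumerate}
\end{proposition}
The essential point is that $M$ affects neither the bounds on the certificates nor the bound on $|\partial A|/J^2$.
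The parameter $s$ serves only to slow down the growth of the graph.

\section{Proofs}
We treat the spectral estimate first, then the construction, and finally choose the parameters.

For a set $U$ of ports, let $\cL_U$ be the set of legal patterns disjoint from $U$.
Let $\pi_U$ be the probability distribution on $\cL_U$ proportional to $\lambda^{|\eta|}$, and define $L_U$ like $L$,
with $\cL_U$ in place of $\cL$. We write $\pi=\pi_\emptyset$.
\begin{lemma}\label{lem:knabe}
The kernel of $L_U$ is spanned by $\sqrt{\pi_U}$, and its non-zero eigenvalues are at least $1/2$.
For every real function $f$ on $\cL_U$,
\be\label{eq:poincare}
\Var_{\pi_U}f\le2\sum_p\ \sum_{\eta,\,\eta+p\in\cL_U}\pi_U(\eta+p)\,\big(f(\eta+p)-f(\eta)\big)^2 .
\ee
\end{lemma}
\textbf{Proof.}
By acyclicity and (\ref{eq:remove}), every legal pattern can be emptied by removing one port at a time.
A vector in the kernel satisfies $\psi(\eta+p)=\sqrt\lambda\,\psi(\eta)$ at each step, so it is a multiple of $\sqrt{\pi_U}$.

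For the gap we square $L_U$, following Knabe \cite{knabe}. Fix two distinct ports $p,q$ and a set $\eta$ of other ports.
Let $\Sigma$ consist of those of $\eta$, $\eta+p$, $\eta+q$, $\eta+p+q$ that lie in $\cL_U$.
Both $l_p$ and $l_q$ preserve $\ell^2(\Sigma)$.
If $|\Sigma|=4$ they commute there, and if $|\Sigma|\le2$ one of them vanishes. In these cases $l_pl_q+l_ql_p\ge0$.

Suppose $|\Sigma|=3$. Then $p$ and $q$ share a node or a wire: otherwise no rule involves both, and $\Sigma$ is a product set.
The missing pattern is not $\eta$. Indeed, if the other three are legal, then by (\ref{eq:remove}) neither $p$ nor $q$ has an
active successor in $\eta+p+q$, and both can be removed. So $l_p$ and $l_q$ have rank one on $\ell^2(\Sigma)$, and
the overlap $\omega$ of their vectors (\ref{eq:vec}) has modulus $\lambda/(1+\lambda)$ or $\sqrt\lambda/(1+\lambda)$.
The non-zero eigenvalues of $l_p+l_q$ are $1\pm|\omega|$, whence
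$$
l_pl_q+l_ql_p=(l_p+l_q)^2-(l_p+l_q)\ge-\sqrt\lambda\,(l_p+l_q).
$$
A port shares a node or a wire with at most three others. Summing over pairs gives
$L_U^2\ge(1-3\sqrt\lambda)L_U=L_U/2$. Applying the resulting gap to the vector $f\sqrt{\pi_U}$ yields (\ref{eq:poincare}).
\qed

\begin{lemma}\label{lem:prob}
If $t$ has a certificate with at most $\ell$ ports, then $\pi(t\in\eta)\ge41^{-\ell}$.
\end{lemma}
\textbf{Proof.}
For any $U$ and $p$, let $x=\pi_U(p\in\eta)$. We have $x<1$, since the empty pattern is legal.
For the indicator of $p\in\eta$, inequality (\ref{eq:poincare}) and $\pi_U(\eta+p)=\lambda\pi_U(\eta)$ give
$x(1-x)\le2\lambda(1-x)$. So $x\le1/18$. Conditioning on one port at a time, we get
$\pi(\cL_U)\ge(17/18)^{|U|}$ for all $U$.

Let $\Gamma$ be the certificate, and let $U$ consist of $\Gamma$ and the ports excluded by a port of $\Gamma$.
Then $|U|\le2\ell$. For $\eta\in\cL_U$ the pattern $\eta\cup\Gamma$ is legal: no exclusion is broken, and the requirement
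of each active port is already met within $\eta$ or within $\Gamma$. The map $\eta\mapsto\eta\cup\Gamma$ is injective, so
$$
\pi(t\in\eta)\ge\lambda^{\ell}\,(17/18)^{2\ell}\ge41^{-\ell}.
$$
\qed

\textbf{Proof of Proposition \ref{prop:gap}.}
On a joint eigenspace of the $P_t$, the operator (\ref{eq:form}) acts as $L+f$, where $f=\sum_{t\ {\rm violated}}E_t$.
If nothing is violated, Lemma \ref{lem:knabe} gives the single zero-energy state
$$
\Omega=V(\sqrt\pi\otimes\Phi),
$$
and a gap of at least $1/2$.

Otherwise the mean $\bar f$ of $f$ under $\pi$ is at least $\mu$, by Lemma \ref{lem:prob} and (\ref{eq:weight}).
Only moves at the violated test ports change $f$, so (\ref{eq:poincare}) gives $\Var_\pi f\le2\bar f$.
By the Cauchy--Schwarz inequality,
$$
\pi(f>0)\ge\frac{\bar f^{\,2}}{\bar f^{\,2}+2\bar f}\ge\frac\mu3 .
$$
Let $Q_1$ project onto $\sqrt\pi$ and let $Q_2$ be the indicator of $f=0$. Then
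$$
\|Q_1+Q_2\|=1+\|Q_2\sqrt\pi\|\le1+\sqrt{1-\mu/3}\le2-\mu/6,
$$
and therefore $L+f\ge\frac12(\id-Q_1)+\frac12(\id-Q_2)\ge\mu/12$.
By Lemma \ref{lem:form}, $H_0$ has kernel $\mathbb{C}\Omega$ and gap at least $\mu/12$.

Each wire carries three of the projectors in $H_0$, and each node at most two more.
Assign the latter to an incident wire, and let $h_e$ be the support projector of the sum of the at most seven projectors
belonging to $e$. Then $H=\sum_eh_e$ has the same kernel as $H_0$, and $H\ge H_0/7$. This is the required system.

To bound the entropy, fix $\eta\in\cL$ and sort the terms of $V(\ket\eta\otimes\Phi)$ according to the values $y$ that are
delivered to $\bar A$. There are at most $2^{|\partial A|}$ choices of $y$. The readings in $A$ determine $y$ and all values in $A$,
while $y$ and the readings in $\bar A$ determine all values in $\bar A$. Hence
$$
V(\ket\eta\otimes\Phi)=\sum_y(V_{\eta,y}\otimes V'_{\eta,y})\Phi ,
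$$
where $V_{\eta,y}$ and $V'_{\eta,y}$ are contractions, with ranges in the subspaces whose active ports are
$\eta\cap A$ and $\eta\cap\bar A$. Let $\phi,\phi'$ be unit vectors on $A,\bar A$, with components
$\phi_{\eta\cap A},\phi'_{\eta\cap\bar A}$ in these subspaces. Then
$$
|\langle\phi\otimes\phi',\Omega\rangle|
\le2^{|\partial A|-k/2}\sum_{\eta\in\cL}\sqrt{\pi(\eta)}\;\|\phi_{\eta\cap A}\|\,\|\phi'_{\eta\cap\bar A}\|
\le2^{|\partial A|-k/2},
$$
again by the Cauchy--Schwarz inequality. So $\|\rho_A\|\le2^{2|\partial A|-k}$.
\qed

\bigskip

We turn to Proposition \ref{prop:net}, starting with a classical code of repeat--accumulate type.
Take $J$ \textit{information bits}, put $m=J/K$, and perform the following three times, each time with a new ordering of the
information bits and with new auxiliary bits.

Divide the ordered information bits into $m$ consecutive blocks of size $K$.
Over each block erect a complete binary tree of depth $d$ with the block as its leaves, and subdivide each edge into $s$ edges.
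Put a bit on every non-leaf vertex, with an \textit{inner check} stating that it is the sum of its one or two children.
Finally add \textit{accumulator bits} $z_1,\ldots,z_m$, with \textit{outer checks} stating that $z_i$ is $z_{i-1}$ plus the
root of the $i$-th tree (where $z_0=0$).

Let $\cB$ be the set of all bits, $\cC$ the set of all checks, and $F\in\F^{\cC\times\cB}$ the check matrix.
Its rows and columns have weight at most three. There are $3m$ outer checks and $3m$ accumulator bits, and
\be\label{eq:sizes}
|\cB|=J+3m\big((K-1)(2s-1)+1\big)\le6sJ,\qquad|\cC|=|\cB|-J .
\ee
Each check defines one bit in terms of earlier ones. This has three consequences.
\begin{enumerate}
\item[(F1)] $F$ is surjective.
\item[(F2)] The columns $F\delta_z$, for accumulator bits $z$, span the vectors supported on outer checks.
\item[(F3)] The solutions of the inner checks are spanned by these $\delta_z$ and by $u_1,\ldots,u_J$, where
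$u_j$ is the indicator of the $j$-th information bit and its $3ds$ ancestors in the trees.
\end{enumerate}
The next lemma is the usual first-moment estimate for such codes; compare \cite{bms}.
\begin{lemma}\label{lem:distance}
The three orderings can be chosen so that every non-zero vector in $\ker F$ has weight greater than $M$.
\end{lemma}
\textbf{Proof.}
Choose them independently and uniformly at random. A non-zero codeword is determined by the non-empty set of its information bits
that equal $1$. Fix such a set, of size $q\le M$. In one ordering its positions $i_1<\cdots<i_q$ form a uniformly random
$q$-subset of $\{1,\ldots,J\}$. We have $z_i=1$ exactly when the first $i$ blocks contain an odd number of these positions.
If this happens for at most $M$ indices $i$, then $i_{2j}-i_{2j-1}\le2KM$ for all $j\le q/2$, and also $i_q>J-2KM$ if $q$ is odd.
The probability of that is at most
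$$
{J\choose\lfloor q/2\rfloor}(2KM)^{\lceil q/2\rceil}\Big/{J\choose q}
\le\left(\frac{4KM^2}{J}\right)^{q/2},
$$
because ${J\choose j-1}\big/{J\choose j}\le2M/J$ for $j\le M$, and $4KM^2\le J$.
A codeword of weight at most $M$ requires this event in all three orderings. The expected number of such non-zero codewords is at most
$$
\sum_{q\ge1}J^q\left(\frac{4KM^2}{J}\right)^{3q/2}=\sum_{q\ge1}4^{-q}<1 .
$$
\qed

Fix such orderings. We use the hypergraph product \cite{tz} of $F$ with itself.
Its qubits are indexed by $(\cB\times\cB)\sqcup(\cC\times\cC)$, so a binary vector on them is a pair of square matrices
$a=(a_1,a_2)$. Put $a^\top=(a_1^\top,a_2^\top)$. For $w\in\F^{\cC\times\cB}$, $b\in\cB$ and $u\in\F^\cB$, define
$$
g(w)=(F^\top w,\ wF^\top),\qquad\sigma(b,u)=(\delta_bu^\top,\ 0).
$$
These satisfy
\be\label{eq:pairing}
\langle g(w),a\rangle=\langle w,Fa_1+a_2F\rangle,\qquad\langle\sigma(b,u),a\rangle=(a_1u)_b .
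\ee
Write $g_{cb}=g(\delta_c\delta_b^\top)$, a vector of weight at most six.

Take two copies of these qubits, one for $A$ and one for $\bar A$. The $X$-tests are, for all $b\in\cB$:
\begin{enumerate}
\item[(T1)] $X(g_{cb})\otimes\id$ and $\id\otimes X(g_{cb})$, for inner checks $c$;
\item[(T2)] $X(g_{cb})\otimes X(g_{cb})$, for outer checks $c$;
\item[(T3)] $X(\sigma(b,\delta_z))\otimes X(\sigma(b,\delta_z))$, for accumulator bits $z$;
\item[(T4)] $X(\sigma(b,u_j))\otimes X(\sigma(b,u_j))$, for $1\le j\le J$.
\end{enumerate}
The $Z$-tests are obtained by replacing each $X(a)$ with $Z(a^\top)$.
Tests of the kinds (T1)--(T3) will be short, and those of kind (T4) long.
As in \cite{bdsw}, the two-sided tests compare parities of shared Bell pairs.
\begin{lemma}\label{lem:tests}
The tests commute. Their common $+1$ eigenspace is spanned by a unit vector $\Phi$ with Schmidt coefficients at most $2^{-J^2/2}$.
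Every other joint eigenspace violates a test of kind (T1)--(T3), or more than $M$ tests of kind (T4).
\end{lemma}
\textbf{Proof.}
Call $w$ inner if its rows indexed by outer checks vanish. Since $g(w)^\top=(w^\top F,Fw^\top)$, formula (\ref{eq:pairing}) shows
that $g(w)^\top$ is orthogonal to every $g(w')$. If $w$ is inner, it is also orthogonal to $\sigma(b,u)$ whenever $u$
satisfies the inner checks.

Let $\Pi$ project onto the common $+1$ eigenspace, in one copy, of the commuting operators $X(g(w))$ and $Z(g(w)^\top)$ with $w$ inner.
It is a real matrix of rank $2^k$, where
$$
k\ge|\cB|^2+|\cC|^2-2|\cB||\cC|=J^2 .
$$
Put $\Phi=2^{-k/2}\sum_x\Pi\ket x\otimes\ket x$. Its non-zero Schmidt coefficients equal $2^{-k/2}$.
It is fixed by the tests (T1), and by $P\otimes P$ for every real orthogonal $P$ that commutes with $\Pi$.
So it is fixed by all tests. Being Pauli operators with a common fixed vector, they commute.

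The vectors $P\Phi$, with $P$ a Pauli operator on both copies, are joint eigenvectors and span the whole space.
It is therefore enough to show that $P\Phi$ is a multiple of $\Phi$ whenever $P$ commutes with all tests (T1)--(T3) and
anticommutes with at most $M$ tests (T4). The $X$-tests see only the $Z$-part of $P$, and the $Z$-tests only its $X$-part.
Exchanging $X$ with $Z$ and transposing preserves $\Phi$ and the set of tests, so we may assume $P=Z(a')\otimes Z(a'')$.

By (T1), $Z(a'')$ commutes with $\Pi$. Hence $P\Phi=(Z(a)\otimes\id)\Phi$, with $a=a'+a''$.
By (\ref{eq:pairing}), the tests (T1) and (T2) give
$$
Fa_1=a_2F,
$$
and the tests (T3) give $a_1\delta_z=0$ for all accumulator bits $z$. So $a_2F\delta_z=0$, and by (F2) the matrix $a_2$
annihilates all vectors supported on outer checks. One such vector is $Fu_j$. Thus
$$
F(a_1u_j)=a_2Fu_j=0 .
$$
The non-zero entries of $a_1u_j$ correspond to violated tests (T4), so there are at most $M$ of them.
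Lemma \ref{lem:distance} forces $a_1u_j=0$ for every $j$.

By (F3), $a_1$ now annihilates all solutions of the inner checks. This means that $a_1=w^\top F$ for some inner $w$.
Then $a_2F=Fw^\top F$, and (F1) gives $a_2=Fw^\top$. So $a=g(w)^\top$, and $P\Phi=\Phi$.
\qed

\textbf{Proof of Proposition \ref{prop:net}.}
We realise the tests by a network made of a \textit{core} and a number of \textit{comparators}.

\textit{The core.}
On each side take one data node per qubit, and the following gates, each of which adds its inputs.
For each $(c,b)\in\cC\times\cB$, a gate adds the $X$-readings over the support of $g_{cb}$.
For each $b\in\cB$ and each bit $b'$ that is not an accumulator bit, a gate computes
$$
\xi(b,b')=\big(X\mbox{-reading of the qubit }(b,b')\big)+\sum_{b''\ {\rm parent\ of}\ b'}\xi(b,b'').
$$
Here a root has no parent, an information bit has three, and every other tree vertex has one.
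When $b'$ is the $j$-th information bit, $\xi(b,b')$ is the sum of the readings over $\sigma(b,u_j)$, and its computation involves
only $1+3ds$ gates. Add the transposed gates for the $Z$-readings.

For a test (T1), feed the appropriate gate into a test node on the same side. For a test (T2) or (T3), send the appropriate value
from $A$ along one wire to $\bar A$, add its counterpart there, and feed the result into a test node.

Every gate has $O(1)$ inputs, and every value is used $O(1)$ times. So each gate, including the distribution of values,
is built from $O(1)$ sum, fork and relay nodes. A port of the core together with all ports upstream of it forms a legal pattern,
because it uses readings of only one type. This gives the short tests certificates of size $O(1)$.

\textit{The comparators.}
Divide the $2J|\cB|$ tests (T4) into groups of $K^2$, which is possible as $K^2$ divides $J$.
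Index one group by $(i,j)\in\{1,\ldots,K\}^2$, and let $\xi_{ij}$ and $\bar\xi_{ij}$ be the two halves of test $(i,j)$,
as computed by the core in $A$ and $\bar A$.

In $A$, a source feeds a complete binary tree of switches with $K^2$ outputs. Output $(i,j)$ is forked.
One branch is added to $\xi_{ij}$ and enters the $i$-th \textit{row tree}. The other branch, which has value $0$, enters the $j$-th
\textit{column tree}. These $2K$ trees are complete binary trees of merge nodes, each with $K$ inputs.
Their outputs cross to $\bar A$ along $2K$ wires, and there each is copied $K$ times by a complete binary tree of forks.
For each $(i,j)$, a copy of row $i$, a copy of column $j$ and $\bar\xi_{ij}$ are added and fed into a test node.

Finally, use relays to subdivide every wire of the comparator, including those that bring in $\xi_{ij}$ and $\bar\xi_{ij}$, into
$s$ wires. Relays on a crossing wire are placed in $A$.

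In a legal pattern at most one output of the switch tree is active. If test $(i,j)$ is active, then so are the outputs of
row tree $i$ and column tree $j$. The active output of the switch tree must then lie in row $i$ and in column $j$, so it is $(i,j)$.
Thus the row carries $\xi_{ij}$, the column carries $0$, and the test has the value $\xi_{ij}+\bar\xi_{ij}$, as required.
For a certificate, take the path from the source to output $(i,j)$, the two paths from there to the test node, and the wires bringing in
$\xi_{ij}$ and $\bar\xi_{ij}$ with everything upstream of them. This uses one output of each switch and one input of each merge
that it meets, and has $O(ds)$ ports. Together with Lemma \ref{lem:tests}, this proves (a) and (b).

\textit{Size and cut.}
The core has $O(|\cB|^2)$ nodes, of which at least $J^2$ are data nodes. The comparators have $O(sJ|\cB|)$ nodes.
All crossing wires lead from $A$ to $\bar A$. There are $12m|\cB|$ of them for the tests (T2) and (T3), and $2K$ for each of the
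$2J|\cB|/K^2$ comparators. So $|\partial A|=16J|\cB|/K$, and (\ref{eq:sizes}) gives (c).

\textit{Growth.}
Let $\cT$ be the graph on $\cB\sqcup\cC$ that joins each check to its bits. The accumulator bits and outer checks form three
paths. In the rest of $\cT$, vertices of degree three are at least $s$ apart, and so are the roots.
Consider a ball of radius $r$, with $1\le r<s/2$. If it misses the three paths, it contains at most one vertex of degree three,
and has $O(r)$ vertices. Otherwise it lies in a ball of radius $2r<s$ centred on one of the paths. That ball consists of a segment
of the path with $O(r)$ pieces of trees attached, each of size $O(r)$. In both cases there are $O(r^2)$ vertices.

Label each node of the core by the index pair of its qubit or gate, a point of $\cT\times\cT$. Each label is used $O(1)$ times,
and a wire of the core changes each coordinate by a distance of at most two. Hence a ball of radius $r<s/4$ within the core has $O(r^4)$ nodes.

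Now take a ball of radius $r\le s/16$ in the whole network. If it misses the core, it contains at most one node of degree three
and has $O(r)$ nodes. Otherwise it lies in a ball of radius $2r$ centred in the core. As the comparators are attached through paths
of $s$ wires, the latter ball consists of $O(r^4)$ nodes of the core, each with at most three paths of length at most $2r$ attached.
This proves (d).
\qed

\textbf{Proof of Theorems \ref{th:volume} and \ref{th:growth}.}
Given $d$ and $s$ with $K=2^d\ge512s$, apply Proposition \ref{prop:net} with
$$
M=41^{\kappa ds}.
$$
By (b), condition (\ref{eq:weight}) holds with $\mu=41^{-\kappa}$. Proposition \ref{prop:gap} provides a trivalent system with the gap
$\Delta=41^{-\kappa}/84$, which does not depend on $d$ or $s$. By (a) and (c),
\be\label{eq:final}
S_\infty(A)\ge J^2-2|\partial A|\ge\frac{J^2}{2}\ge\frac{K}{192s}\,|\partial A|,\qquad\log N\le C_0\,ds,
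\ee
with an absolute constant $C_0$.

For Theorem \ref{th:volume} take $s=1$. Then $S_\infty(A)\ge N/(2\kappa)$ and $N\le K^{C_0}$, so
$|\partial A|\le96N/K\le96N^{1-1/C_0}$. For large $d$ this is at most $N^{1-\epsilon}$, with $\epsilon=1/(2C_0)$.

For Theorem \ref{th:growth} let $s$ be a large power of two and take $K=s^{\nu+2}$. By (\ref{eq:final}),
$$
S_\infty(A)\ge\frac{s^{\nu+1}}{192}\,|\partial A|,\qquad\log N\le C_0(\nu+2)\,s\log s ,
$$
which gives the entropy bound once $s$ is large. For $r\le s/16$ the growth bound follows from (d).
For $r>s/16$ we have both
$$
\log v(r)\le\lceil16r/s\rceil\log v(s/16)=O\Big(\frac rs\log s\Big)
$$
and $\log v(r)\le\log N=O(\nu s\log s)$. The geometric mean of these two bounds is $O(\sqrt{\nu r}\,\log s)$, and $s<16r$.
\qed

\textbf{Proof of Corollary \ref{cor:phase}.}
We follow \cite{vmv,mavv}. Constants may depend on $\nu,\beta,\gamma$. Three known facts are used.
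First, up to a phase the ground state evolves in $\theta$ under the generator $\sum_eG_e$, where
$G_e=\int dt\,W(t)\,e^{iHt}h_e'e^{-iHt}$ and the real function $W$ satisfies
$\int_{|t|\ge\tau}dt\,|W(t)|\le C\exp(-\tau^{2/3})$ \cite{bmns}.
Second, by the Lieb--Robinson bound on graphs of bounded degree \cite{ns}, restricting $H$ to the ball of radius $r$ about an end of $e$
changes $e^{iHt}h_e'e^{-iHt}$ by at most $C\exp(C|t|-r)$ in norm.
Third, a term $G$ of a generator contributes at most $C\|G\|\log D$ to $|dS(A)/d\theta|$ if its support has dimension $D$,
and nothing if its support lies on one side of the cut \cite{vmv,skew}.

The first two facts give $G_e=\sum_{r\ge1}G_{e,r}$, where $G_{e,r}$ is self-adjoint, is supported in the ball of radius $r$, and has
norm at most $C\exp(-cr^{2/3})$. This ball meets both sides for at most $3v(r)|\partial A|$ edges $e$. By the third fact,
$$
\left|\frac{dS(A)}{d\theta}\right|\le C|\partial A|\sum_{r\ge1}v(r)^2\exp(-cr^{2/3}).
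$$
The growth bound of Theorem \ref{th:growth} makes the sum bounded uniformly in $N$. Integrating over $\theta$ finishes the proof.
\qed

\end{document}
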